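\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\calclayout
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lw}{\mathcal{L}_w}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}_n(w,\lambda,\Lambda)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The weighted Kato estimate]{A short proof of the Kato estimate for
degenerate elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
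\subjclass[2020]{Primary 35J70, 47B44; Secondary 42B37, 60G46}

\begin{abstract}
We give a short proof of the estimate
$\|\Lw^{1/2}f\|_{L^2(w)}\approx\|\nabla f\|_{L^2(w)}$ for
$\Lw=-w^{-1}\dv\A\nabla$ on $\R^n$, where $w\in A_2$ and $w^{-1}\A$ is
complex, bounded and uniformly elliptic. Nothing is assumed about the heat
kernel. We approximate $f$ on each cube by a solution of $\Lw u=0$, and
control the errors by a telescoping sum built from orthogonal projections
onto spaces of solutions. The proof uses no stopping time, no off-diagonal
estimates and no weighted Littlewood--Paley theory, and its constants are
polynomial in the ellipticity ratio and the $A_2$ constant.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove the Kato square root estimate for degenerate
elliptic operators by an argument that needs little more than Hilbert space
geometry and Doob's maximal inequality.

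We begin with some history. The square root problem originates in the work of
Kato~\cite{Kato61}. For uniformly elliptic operators on $\R^n$ it was solved by
Hofmann, Lacey and McIntosh~\cite{HLM} under Gaussian heat kernel bounds, and
by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian~\cite{AHLMT} in general.
Cruz-Uribe and Rios allowed the ellipticity to degenerate like an $A_2$ weight.
In~\cite{CR12} they assumed Gaussian bounds and H\"older continuity of the heat
kernel, a hypothesis they call Condition~(G), and in~\cite{CR15} they removed
it. Auscher, Ros\'en and Rule~\cite{ARR} gave a first order proof, and Ataei,
Egert and Nystr\"om~\cite{AEN} gave a streamlined second order proof that
also covers parabolic operators.

These proofs share one plan, which is still followed in the most recent work
on the subject~\cite{Haardt,Nystrom}. Kernel bounds or off-diagonal bounds are
combined with Littlewood--Paley theory to replace a square function by its
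principal part. The principal part is then shown to define a Carleson measure
by a local $Tb$ argument, which involves a decomposition of $\C^n$ into cones,
a stopping time and, in the weighted case, the $A_\infty$ property. We will
need none of these steps.

To state the result, let $w$ be a weight on $\R^n$ and put $\sigma=w^{-1}$. We
identify weights with the measures they define, and write $w\in A_2$ if
\[
[w]_{A_2}=\sup_Q\frac{w(Q)\,\sigma(Q)}{|Q|^2}<\infty ,
\]
where $Q$ ranges over all cubes. For $0<\lambda\le\Lambda<\infty$, the class
$\E$ consists of the measurable complex $n\times n$ matrix functions $\A$ such
that, for almost every $x$ and all $\xi,\zeta\in\C^n$,
\begin{equation}\label{eq:ell}
\re\A(x)\xi\cdot\bar\xi\ge\lambda w(x)|\xi|^2,\qquad
|\A(x)\xi\cdot\bar\zeta|\le\Lambda w(x)|\xi||\zeta| .
\end{equation}
The operator $\Lw=-w^{-1}\dv\A\nabla$, its square root and the Sobolev space
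$H_0^1(w)$ are defined in Section~\ref{sec:operator}. We will prove the
following.

\begin{theorem}\label{thm:main}
Let $w\in A_2$ and $\A\in\E$. Then the domain of $\Lw^{1/2}$ is $H_0^1(w)$,
and there is a constant $C=C(n,\lambda,\Lambda,[w]_{A_2})$ such that for every
$f\in H^1_0(w)$,
\[
C^{-1}\|\nabla f\|_{L^2(w)}\le\|\Lw^{1/2}f\|_{L^2(w)}\le C\|\nabla f\|_{L^2(w)} .
\]
\end{theorem}

This is the main theorem of~\cite{CR12} with Condition~(G) deleted, that is,
the theorem of~\cite{CR15}. Our contribution is the proof, which to our
knowledge is new even when $w=1$.

As usual, it is enough to show that for all $\A\in\E$,
\begin{equation}\label{eq:half}
\|\Lw^{1/2}f\|_{L^2(w)}\le C\|\nabla f\|_{L^2(w)},\qquad f\in D(\Lw).
\end{equation}
Indeed, $D(\Lw)$ is dense in $H_0^1(w)$ and $\Lw^{1/2}$ is closed, so
\eqref{eq:half} extends to $H_0^1(w)$. It also applies to $\Lw^*$, since
$\A^*\in\E$. Hence for $f\in D(\Lw)$,
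\[
\lambda\|\nabla f\|_{L^2(w)}^2\le\re\langle\Lw^{1/2}f,(\Lw^*)^{1/2}f\rangle_w
\le C\|\Lw^{1/2}f\|_{L^2(w)}\|\nabla f\|_{L^2(w)} .
\]
The norm of $H_0^1(w)$ and the graph norm of $\Lw^{1/2}$ are therefore
equivalent on $D(\Lw)$. This subspace is dense for both norms, and
Theorem~\ref{thm:main} follows.

\medskip

We will deduce \eqref{eq:half} from an approximation property: for each cube
$Q$ in a triadic grid there is a solution $u_Q$ of $\Lw u=0$ in $Q$ such that
\begin{equation}\label{eq:approx-intro}
\sum_Q\frac1{\ell(Q)^2}\int_Q|f-u_Q|^2\,w\,dx\le C\|\nabla f\|_{L^2(w)}^2 .
\end{equation}
The function $u_Q$ is the solution of least weighted Dirichlet integral whose
mean and mean gradient on $Q$ are those of $f$. The reason that
\eqref{eq:approx-intro} holds is that a solution in $Q$ remains a solution in
every subcube. The orthogonal projections onto gradients of piecewise
solutions therefore increase as the cubes shrink, whether or not $\A$ is
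self-adjoint. Applied to constant vectors and averaged, they produce a
submartingale of matrices that are bounded \emph{and uniformly positive
definite on every cube}. There are thus no bad cubes at which to stop.

Several ideas come from earlier work. Inequality \eqref{eq:approx-intro} is an
analog of Dorronsoro's theorem~\cite{Dor}, with solutions in place of affine
functions. Our matrices are a variant of the coarse-grained matrices of
quantitative homogenization, and their monotonicity is the subadditivity used
in that theory; see Armstrong, Kuusi and Mourrat~\cite{AKM19} and Armstrong
and Kuusi~\cite{AK}. Lemma~\ref{lem:poincare} is a weighted form of the
multiscale Poincar\'e inequality of~\cite[Proposition~6.1]{AKM16}. When $n=1$
the gradients $\nabla u_Q$ form an adapted martingale of the kind used by
Coifman, Jones and Semmes~\cite{CJS} for the Cauchy integral. The reduction in
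Section~\ref{sec:resolvent} is standard (cf.~\cite{AHLMT}). We prove
everything that we use from these sources.

Section~\ref{sec:operator} contains the definitions. In
Sections~\ref{sec:poincare} and~\ref{sec:martingale} we prove two inequalities
that do not involve $\A$; the second is the core of the paper. The proof of
\eqref{eq:half} then takes three steps. In Section~\ref{sec:resolvent} we
reduce it to a square function estimate for the resolvent, in
Section~\ref{sec:local} we reduce that estimate to \eqref{eq:approx-intro},
and in Section~\ref{sec:proof} we prove \eqref{eq:approx-intro}.

From now on $\|\cdot\|$, $\|\cdot\|_Q$ and $\|\cdot\|_\sigma$ are the norms of
$L^2(w)$, $L^2(Q,w)$ and $L^2(\sigma)$, for scalar or vector functions, and
$\langle\cdot,\cdot\rangle_w$ is the inner product of $L^2(w)$. We write
$\xi\cdot\zeta=\sum_j\xi_j\zeta_j$, and $|m|$ for the Hilbert--Schmidt norm of
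a matrix $m$. Cubes are open, with sides parallel to the axes, and $\ell(Q)$
is the side length of $Q$. Constants $C(n)$ depend only on the dimension and
may change from line to line.

\section{The Operator and Its Local Solutions}\label{sec:operator}

Let $H_0^1(w)$ be the completion of $C_c^\infty(\R^n)$ in the norm
$(\|f\|^2+\|\nabla f\|^2)^{1/2}$. Since $\sigma$ is locally integrable,
$L^2(w)\subset L^1_{\mathrm{loc}}$. So $H_0^1(w)$ is a space of functions, and
$\nabla$ is the distributional gradient. By \eqref{eq:ell}, the form
$\int\A\nabla f\cdot\overline{\nabla g}\,dx$ with domain $H_0^1(w)$ is densely
defined, closed and sectorial in $L^2(w)$.

We use the following facts, which hold for any accretive form of this kind;
see Kato~\cite[\S V.3.11 and \S VI.2.1]{Kato66}. There is a maximal accretive
operator $\Lw$, whose domain is dense in $H_0^1(w)$, such that
\begin{equation}\label{eq:form}
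\langle\Lw f,g\rangle_w=\int_{\R^n}\A\nabla f\cdot\overline{\nabla g}\,dx,
\qquad f\in D(\Lw),\quad g\in H_0^1(w).
\end{equation}
Its adjoint is the operator obtained from $\A^*$. The resolvents
$R_s=(I+s\Lw)^{-1}$, $s>0$, are contractions on $L^2(w)$. There is a unique
maximal accretive square root $\Lw^{1/2}$; it has $D(\Lw)$ as a core, its
adjoint is $(\Lw^*)^{1/2}$, and
\begin{equation}\label{eq:root}
\Lw^{1/2}f=\frac1\pi\int_0^\infty s^{-1/2}R_s\Lw f\,ds,\qquad f\in D(\Lw).
\end{equation}

For a cube $Q$, let $H^1(Q,w)$ be the completion of $C^\infty(\overline Q)$ in
the norm $(\|u\|_Q^2+\|\nabla u\|_Q^2)^{1/2}$. It embeds in $W^{1,1}(Q)$. The
space of \emph{solutions} $\Sol(Q)$ consists of all $u\in H^1(Q,w)$ such that
\begin{equation}\label{eq:sol}
\int_Q\A\nabla u\cdot\overline{\nabla\varphi}\,dx=0,
\qquad\varphi\in C_c^\infty(Q).
\end{equation}
This is a closed subspace of $H^1(Q,w)$ that contains the constants. If
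$S\subset Q$ is a cube, restriction maps $\Sol(Q)$ into $\Sol(S)$.

\section{A Weighted Poincar\'e Inequality}\label{sec:poincare}

For $\tau\in\{0,\frac12\}^n$ and $k\in\Z$, let
\[
\D_k^\tau=\{3^{-k}(z+\tau+(0,1)^n):z\in\Z^n\},\qquad
\D^\tau=\bigcup_{k\in\Z}\D_k^\tau .
\]
Since $3\tau-\tau\in\Z^n$, each cube of $\D^\tau_k$ is, up to a null set, the
union of $3^n$ cubes of $\D^\tau_{k+1}$, called its children. Except in
Section~\ref{sec:local}, we fix $\tau$ and drop it from the notation.

Let $P_kg$ be the function that equals $|Q|^{-1}\int_Qg\,dx$ on each
$Q\in\D_k$. We have $|\int_Qg\,dx|^2\le\sigma(Q)\|g\|_Q^2$ for every cube $Q$,
and so
\begin{equation}\label{eq:avg}
\|P_jg\|_Q\le[w]_{A_2}^{1/2}\|g\|_Q,\qquad Q\in\D_k,\quad j\ge k .
\end{equation}
The next lemma bounds the oscillation of a function in terms of the averages
of its gradient, with little weight given to small scales.

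\begin{lemma}\label{lem:poincare}
If $Q\in\D_k$ and $h\in H^1(Q,w)$, then
\[
\|h-P_kh\|_Q\le C(n)[w]_{A_2}^{1/2}\sum_{r=1}^\infty r\,3^{-k-r}
\|P_{k+r}\nabla h\|_Q .
\]
\end{lemma}

\begin{proof}
Fix $i\ge k$ and a cube $R\in\D_i$ contained in $Q$, and let $\ell=3^{-i-1}$.
Let $S$ and $S'=S+\ell e_\nu$ be children of $R$, with common face in the
hyperplane $x_\nu=c$. Put $\psi=(\ell-|x_\nu-c|)\chi_{S\cup S'}$. Integration
by parts in $x_\nu$ gives
\[
\int_{S'}h\,dx-\int_Sh\,dx=\int_R\psi\,\partial_\nu h\,dx .
\]
Write $\psi=\sum_{j>i}\psi_j$, where $\psi_{i+1}=P_{i+1}\psi$ and
$\psi_j=P_j\psi-P_{j-1}\psi$ for $j>i+1$. Since $0\le\psi\le\ell$ and $\psi$
is $1$-Lipschitz on each child of $R$, we have $|\psi_j|\le3^{1-j}$. Moreover,
$\psi_j$ is constant on the cubes of $\D_j$. Hence
\[
\Big|\int_{S'}h\,dx-\int_Sh\,dx\Big|\le\sum_{j>i}3^{1-j}\int_R|P_j\nabla h|\,dx .
\]
Any two children of $R$ are joined by a chain of at most $2n$ adjacent pairs.
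It follows that almost everywhere on $Q$,
\[
|P_{i+1}h-P_ih|\le C(n)\sum_{j>i}3^{-j}P_i\big(|P_j\nabla h|\big).
\]
Take norms, apply \eqref{eq:avg} to $P_i$, and sum over $i\ge k$. Each $j$
occurs $j-k$ times. Since $P_ih\to h$ almost everywhere, Fatou's lemma
finishes the proof.
\end{proof}

\begin{remark}\label{rem:closed}
With \eqref{eq:avg}, the lemma gives the ordinary Poincar\'e inequality
$\|h-P_kh\|_Q\le C(n)[w]_{A_2}\ell(Q)\|\nabla h\|_Q$. In particular, the
images of $H^1(Q,w)$ and of $\Sol(Q)$ under $\nabla$ are closed in
$L^2(Q,w;\C^n)$.
\end{remark}

\section{A Martingale Square Function Inequality}\label{sec:martingale}

In this section $\sigma$ may be any positive, locally integrable weight. Let
$\langle g\rangle_Q=\sigma(Q)^{-1}\int_Qg\,d\sigma$, and let $E_kg$ equal
$\langle g\rangle_Q$ on each $Q\in\D_k$. The functions $E_kg$ form a
martingale, so
\begin{equation}\label{eq:doob}
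\sum_k\|E_{k+1}g-E_kg\|_\sigma^2\le\|g\|_\sigma^2,\qquad
\big\|\sup_k|E_kg|\big\|_\sigma\le2\|g\|_\sigma .
\end{equation}
The first inequality is Bessel's and the second is Doob's
(see~\cite[\S3.2]{HNVW}). We now show that the first survives when the
constants are replaced by other spaces that are stable under restriction.

\begin{proposition}\label{prop:mart}
Let $K\ge1$. For each $Q\in\D$, let $X(Q)$ be a closed subspace of
$L^2(Q,\sigma;\C^n)$, and assume that:
\begin{enumerate}
\item[(i)] if $g\in X(Q)$ and $S$ is a child of $Q$, then $g|_S\in X(S)$;
\item[(ii)] for each $p\in\C^n$ there is $g\in X(Q)$ with
$\langle g\rangle_Q=p$ and $\langle|g|^2\rangle_Q\le K|p|^2$.
\end{enumerate}
Then for each $F\in L^2(\sigma;\C^n)$ there are functions
$U_k\in L^2(\sigma;\C^n)$, $k\in\Z$, such that $U_k|_Q\in X(Q)$ for all
$Q\in\D_k$, $E_kU_k=E_kF$, and
\[
\sum_{k\in\Z}\|U_{k+1}-U_k\|_\sigma^2\le20nK^3\|F\|_\sigma^2 .
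\]
\end{proposition}

\begin{proof}
\textsc{Step 1: The matrices.} Let $\Pi_Q$ be the orthogonal projection of
$L^2(Q,\sigma;\C^n)$ onto $X(Q)$. Regarding vectors as constant functions,
define an $n\times n$ matrix $m_Q$ by $m_Qp=\langle\Pi_Qp\rangle_Q$. Then
\[
m_Qp\cdot\bar q=\big\langle\Pi_Qp\cdot\overline{\Pi_Qq}\big\rangle_Q ,
\]
so $m_Q$ is Hermitian and $0\le m_Q\le I$. If $g$ is as in (ii), then
\[
|p|^2=\langle g\cdot\bar p\rangle_Q
=\big\langle g\cdot\overline{\Pi_Qp}\big\rangle_Q
\le K^{1/2}|p|\,(m_Qp\cdot\bar p)^{1/2}.
\]
Thus, if $m_k$ is the function that equals $m_Q$ on each $Q\in\D_k$,
\begin{equation}\label{eq:m}
K^{-1}I\le m_k\le I .
\end{equation}

Let $\Pi_k$ be the orthogonal projection in $L^2(\sigma;\C^n)$ that acts as
$\Pi_Q$ on each $Q\in\D_k$. If $p\in L^2(\sigma;\C^n)$ is constant on the
cubes of $\D_k$, then
\begin{equation}\label{eq:Pi}
E_k\Pi_kp=m_kp,\qquad\|\Pi_kp\|_\sigma^2=\int m_kp\cdot\bar p\,d\sigma .
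\end{equation}
Put $\delta_k=m_{k+1}-m_k$ and $d_k=E_k\delta_k$. By (i), the range of $\Pi_k$
is contained in that of $\Pi_{k+1}$. So for the same $p$,
\begin{equation}\label{eq:pyth}
\|(\Pi_{k+1}-\Pi_k)p\|_\sigma^2=\|\Pi_{k+1}p\|_\sigma^2-\|\Pi_kp\|_\sigma^2
=\int d_kp\cdot\bar p\,d\sigma .
\end{equation}
Taking $p$ supported on one cube, we see that $d_k\ge0$. By \eqref{eq:m} it
follows that $0\le\tr d_k\le K\tr(m_kd_k)$, and in particular
\begin{equation}\label{eq:a}
a_k:=E_k\big(|m_{k+1}|^2-|m_k|^2\big)=E_k\big(|\delta_k|^2\big)+2\tr(m_kd_k)\ge0 .
\end{equation}

\textsc{Step 2: The approximants.} Define
\[
F_k=E_kF,\qquad p_k=m_k^{-1}F_k,\qquad U_k=\Pi_kp_k .
\]
Then $|p_k|\le K|F_k|$, $U_k|_Q\in X(Q)$ for $Q\in\D_k$, and $E_kU_k=F_k$ by
\eqref{eq:Pi}. We split
\[
U_{k+1}-U_k=\Pi_{k+1}(p_{k+1}-p_k)+(\Pi_{k+1}-\Pi_k)p_k .
\]
For the first term we use \eqref{eq:Pi}, the inequality
$m_{k+1}\le Km_{k+1}^2$, and the identity
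$m_{k+1}(p_{k+1}-p_k)=F_{k+1}-F_k-\delta_kp_k$. These give
\begin{align*}
\|\Pi_{k+1}(p_{k+1}-p_k)\|_\sigma^2
&\le K\|F_{k+1}-F_k-\delta_kp_k\|_\sigma^2\\
&\le2K\|F_{k+1}-F_k\|_\sigma^2+2K^3\int E_k\big(|\delta_k|^2\big)|F_k|^2\,d\sigma .
\end{align*}
For the second term, \eqref{eq:pyth} gives
\[
\|(\Pi_{k+1}-\Pi_k)p_k\|_\sigma^2\le\int(\tr d_k)|p_k|^2\,d\sigma
\le K^3\int\tr(m_kd_k)|F_k|^2\,d\sigma .
\]
Therefore, by \eqref{eq:a},
\begin{equation}\label{eq:incr}
\|U_{k+1}-U_k\|_\sigma^2\le4K\|F_{k+1}-F_k\|_\sigma^2+4K^3\int a_k|F_k|^2\,d\sigma .
\end{equation}

\textsc{Step 3: Summation.} We argue as in a standard proof of the dyadic
Carleson embedding. Let $F_k^*=\sup_{j\le k}|F_j|$ and
$J_k=\int|m_k|^2(F_k^*)^2\,d\sigma$. By \eqref{eq:m} and \eqref{eq:doob},
$0\le J_k\le4n\|F\|_\sigma^2$. The function $F_k^*$ is constant on the cubes
of $\D_k$ and increases with $k$. Since $a_k\ge0$, we get
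\[
\int a_k|F_k|^2\,d\sigma\le\int a_k(F_k^*)^2\,d\sigma
=\int\big(|m_{k+1}|^2-|m_k|^2\big)(F_k^*)^2\,d\sigma\le J_{k+1}-J_k .
\]
The right side telescopes. Summing \eqref{eq:incr} and using \eqref{eq:doob},
we obtain the bound $(4K+16nK^3)\|F\|_\sigma^2$.
\end{proof}

\section{Reduction to a Resolvent Estimate}\label{sec:resolvent}

We now start the proof of \eqref{eq:half}. The first step uses only that $\Lw$
is maximal accretive.

\begin{lemma}\label{lem:resolvent}
For all $f\in D(\Lw)$,
\[
\|\Lw^{1/2}f\|^2\le\frac{32}{\pi^2}\int_0^\infty\|f-R_sf\|^2\,\frac{ds}{s^2}.
\]
\end{lemma}

\begin{proof}
Let $T_s=I-R_s=s\Lw R_s$. Then $\frac d{ds}T_s=s^{-1}T_sR_s$ and
$\|T_sf\|\le\min(s\|\Lw f\|,2\|f\|)$. Put
$I_j=\int_0^\infty s^{-3/2}T_s^jf\,ds$ for $j=1,2$. Integration by parts gives
\[
I_j=2j\int_0^\infty s^{-3/2}T_s^jR_sf\,ds .
\]
For $j=1$ this says that $I_1=2(I_1-I_2)$, or $I_1=2I_2$. Hence, by
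\eqref{eq:root} and the case $j=2$,
\[
\Lw^{1/2}f=\frac{I_1}\pi=\frac8\pi\int_0^\infty s^{-3/2}R_sT_s^2f\,ds .
\]
So for every $g\in L^2(w)$,
\begin{equation}\label{eq:cs}
|\langle\Lw^{1/2}f,g\rangle_w|^2\le\frac{64}{\pi^2}
\int_0^\infty\|T_sf\|^2\,\frac{ds}{s^2}\int_0^\infty\|T_s^*R_s^*g\|^2\,\frac{ds}s .
\end{equation}
Let $y=R_s^*g$. Since $\Lw^*$ is accretive,
$\re\langle T_s^*y,R_s^*y\rangle_w\ge0$. As $y=T_s^*y+R_s^*y$, this gives
\[
-\frac d{ds}\|R_s^*g\|^2=\frac2s\re\langle T_s^*y,y\rangle_w
\ge\frac2s\|T_s^*R_s^*g\|^2 .
\]
The last integral in \eqref{eq:cs} is therefore at most $\frac12\|g\|^2$.
\end{proof}

\section{Reduction to Approximation by Solutions}\label{sec:local}

Next we show that if $f$ is close to a solution on every cube of side length
comparable to $\sqrt s$, then $f$ is close to $R_sf$. The proof is
Caccioppoli's argument. Here we use all $2^n$ grids, so that the cubes of a
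given size overlap. Let $\mathcal Q_k=\bigcup_\tau\D_k^\tau$.

\begin{lemma}\label{lem:local}
There is $c(n)>0$ such that the following holds with
$\varepsilon=c(n)\lambda/\Lambda^2$. If $f\in L^2(w)$, $k\in\Z$ and
$0<s\le\varepsilon9^{-k}$, then for any choice of $u_Q\in\Sol(Q)$,
\[
\|f-R_sf\|^2\le4\sum_{Q\in\mathcal Q_k}\|f-u_Q\|_Q^2 .
\]
\end{lemma}

\begin{proof}
Fix a non-negative $\rho\in C_c^\infty((0,1)^n)$ that is positive on
$[\frac14,\frac34]^n$. Every cube in $\mathcal Q_k$ has the form
$Q=3^{-k}(y+(0,1)^n)$ with $y\in\frac12\Z^n$. Set
\[
\eta_Q(x)=\rho(3^kx-y)\Big(\sum_{y'\in\frac12\Z^n}\rho(3^kx-y')^2\Big)^{-1/2}.
\]
Then $\eta_Q\in C_c^\infty(Q)$, $\sum_{Q\in\mathcal Q_k}\eta_Q^2=1$ and
$|\nabla\eta_Q|\le C(n)3^k$.

Let $h=R_sf$ and $v=f-h=s\Lw h$. Fix $Q$, and write $\eta=\eta_Q$ and
$z=h-u_Q\in H^1(Q,w)$. The function $\eta^2z$ is a limit in $H^1(Q,w)$ of
functions in $C_c^\infty(Q)$, so it is an admissible test function in both
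\eqref{eq:form} and \eqref{eq:sol}. By \eqref{eq:ell},
\begin{align*}
\re\int_Q\eta^2v\bar z\,w\,dx
&=s\re\int_Q\A\nabla z\cdot\overline{\nabla(\eta^2z)}\,dx\\
&\ge s\int_Q\big(\lambda\eta^2|\nabla z|^2
-2\Lambda\eta|\nabla z||z||\nabla\eta|\big)\,w\,dx\\
&\ge-\frac{s\Lambda^2}\lambda\|\nabla\eta\|_\infty^2\|z\|_Q^2
\ge-2^{-n-3}\|z\|_Q^2,
\end{align*}
provided $c(n)$ is small enough. Since $f-u_Q=v+z$, we have
$|v|^2\le|f-u_Q|^2-2\re(v\bar z)$ and $|z|^2\le2|f-u_Q|^2+2|v|^2$. Hence
\[
\int_Q\eta_Q^2|v|^2\,w\,dx\le\|f-u_Q\|_Q^2+2^{-n-2}\|z\|_Q^2
\le2\|f-u_Q\|_Q^2+2^{-n-1}\|v\|_Q^2 .
\]
Sum over $Q\in\mathcal Q_k$. No point lies in more than $2^n$ of these cubes,
so the last terms add up to at most $\frac12\|v\|^2$, which we absorb on the
left.
\end{proof}

Apply this lemma on each interval $\varepsilon9^{-k-1}<s\le\varepsilon9^{-k}$,
over which $s^{-2}$ has integral $8\cdot9^k/\varepsilon$. By
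Lemma~\ref{lem:resolvent} we conclude that for $f\in D(\Lw)$ and any choice of
$u_Q\in\Sol(Q)$,
\begin{equation}\label{eq:reduced}
\|\Lw^{1/2}f\|^2\le C(n)\frac{\Lambda^2}\lambda\sum_\tau\sum_{Q\in\D^\tau}
\frac{\|f-u_Q\|_Q^2}{\ell(Q)^2}.
\end{equation}

\section{Proof of the Main Theorem}\label{sec:proof}

It remains to choose the solutions $u_Q$, and we may do so one grid at a time.
Let $\kappa=\Lambda/\lambda$. We first check that solutions can have any
prescribed mean gradient.

\begin{lemma}\label{lem:dirichlet}
For each $Q\in\D$ and $\xi\in\C^n$ there is $u\in\Sol(Q)$ such that
\[
\int_Q\nabla u\,dx=|Q|\,\xi,\qquad\|\nabla u\|_Q^2\le\kappa^2|\xi|^2w(Q).
\]
\end{lemma}

\begin{proof}
We solve the Dirichlet problem with boundary values $\xi\cdot x$. Let $V$ be
the closure of $\{\nabla\varphi:\varphi\in C_c^\infty(Q)\}$ in
$L^2(Q,w;\C^n)$. Every element of $V$ has Lebesgue integral zero. By the
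Lax--Milgram lemma there is $g\in V$ such that
$\int_Q\A(\xi+g)\cdot\overline{g'}\,dx=0$ for all $g'\in V$. By
Remark~\ref{rem:closed}, $\xi+g=\nabla u$ for some $u\in H^1(Q,w)$. Then
$u\in\Sol(Q)$ and $\int_Q\nabla u\,dx=|Q|\xi$. Taking $g'=g$, we get
\[
\lambda\|\nabla u\|_Q^2\le\re\int_Q\A\nabla u\cdot\bar\xi\,dx
\le\Lambda\|\nabla u\|_Q\,|\xi|\,w(Q)^{1/2}.\qedhere
\]
\end{proof}

We can now prove \eqref{eq:approx-intro}.

\begin{proposition}\label{prop:approx}
For each $f\in H_0^1(w)$ there are solutions $u_Q\in\Sol(Q)$, $Q\in\D$, such
that
\[
\sum_{Q\in\D}\frac{\|f-u_Q\|_Q^2}{\ell(Q)^2}
\le C(n)\kappa^6[w]_{A_2}^5\|\nabla f\|^2 .
\]
\end{proposition}

\begin{proof}
Recall that $\sigma=w^{-1}$. The map $g\mapsto wg$ is an isometry of $L^2(w)$
onto $L^2(\sigma)$, and $\int_Qwg\,d\sigma=\int_Qg\,dx$. We apply
Proposition~\ref{prop:mart} with
\[
X(Q)=\{w\nabla u:u\in\Sol(Q)\},\qquad F=w\nabla f,\qquad K=\kappa^2[w]_{A_2}.
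\]
The spaces $X(Q)$ are closed by Remark~\ref{rem:closed}, and (i) holds because
solutions restrict to solutions. To check (ii), take $u$ from
Lemma~\ref{lem:dirichlet} with $\xi=p\,\sigma(Q)/|Q|$. Then
$\langle w\nabla u\rangle_Q=p$ and
\[
\big\langle|w\nabla u|^2\big\rangle_Q=\frac{\|\nabla u\|_Q^2}{\sigma(Q)}
\le\kappa^2\,\frac{w(Q)\sigma(Q)}{|Q|^2}\,|p|^2\le K|p|^2 .
\]

Let $U_k$ be given by Proposition~\ref{prop:mart}, and put $G_k=w^{-1}U_k$.
Then
\begin{equation}\label{eq:G}
P_kG_k=P_k\nabla f,\qquad
\sum_k\|G_{k+1}-G_k\|^2\le20nK^3\|\nabla f\|^2 .
\end{equation}
On each $Q\in\D_k$ we have $G_k=\nabla u_Q$ for some $u_Q\in\Sol(Q)$. Adding a
constant to $u_Q$, we may assume that $\int_Q(f-u_Q)\,dx=0$. By the first part
of \eqref{eq:G}, for every $r\ge1$,
\[
P_{k+r}\nabla(f-u_Q)=P_{k+r}(G_{k+r}-G_k)\quad\text{on }Q .
\]
Lemma~\ref{lem:poincare} and \eqref{eq:avg} therefore give
\[
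\frac{\|f-u_Q\|_Q}{\ell(Q)}\le C(n)[w]_{A_2}\sum_{r=1}^\infty r\,3^{-r}
\|G_{k+r}-G_k\|_Q .
\]
Take the $\ell^2$ norm over all $k\in\Z$ and $Q\in\D_k$, and write
$G_{k+r}-G_k$ as a sum of $r$ consecutive differences. By Minkowski's
inequality,
\[
\Big(\sum_{Q\in\D}\frac{\|f-u_Q\|_Q^2}{\ell(Q)^2}\Big)^{1/2}
\le C(n)[w]_{A_2}\sum_{r=1}^\infty r^23^{-r}
\Big(\sum_k\|G_{k+1}-G_k\|^2\Big)^{1/2}.
\]
The second part of \eqref{eq:G} now yields the desired inequality.
\end{proof}

Finally, apply Proposition~\ref{prop:approx} to each of the $2^n$ grids and
insert the result in \eqref{eq:reduced}. For all $f\in D(\Lw)$ we obtain
\[
\|\Lw^{1/2}f\|_{L^2(w)}\le C(n)\,\Lambda^{1/2}
\Big(\frac\Lambda\lambda\Big)^{7/2}[w]_{A_2}^{5/2}\,\|\nabla f\|_{L^2(w)} .
\]
This is \eqref{eq:half}, and Theorem~\ref{thm:main} is proved.\qed

\end{document}
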